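\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\CC}{\mathbb C}\newcommand{\DD}{\mathbb D}\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}\newcommand{\gh}{\mathfrak h}
\newcommand{\gp}{\mathfrak p}\newcommand{\Ls}{\Lambda^{\sharp}}
\newcommand{\Bun}{\on{Bun}}\newcommand{\Gr}{\on{Gr}}\newcommand{\Nilp}{\on{Nilp}}
\newcommand{\Hom}{\on{Hom}}\newcommand{\RHom}{\on{RHom}}\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}\newcommand{\Aut}{\on{Aut}}\newcommand{\Rep}{\on{Rep}}
\newcommand{\QCoh}{\on{QCoh}}\newcommand{\Sat}{\on{Sat}}\newcommand{\GL}{\on{GL}}
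\newcommand{\Spec}{\on{Spec}}\newcommand{\RG}{\on{R\Gamma}}\newcommand{\CT}{\on{CT}}
\newcommand{\cHom}{\mathcal H om}\newcommand{\He}{\mathsf H}
\newcommand{\pH}{{}^p\!H}\newcommand{\iso}{\simeq}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pp}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1.}}

\begin{document}

\title[Twisted geometric Langlands correspondence]{Twisted geometric Langlands correspondence for irreducible local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple simply-connected group and $X$ a complex curve of genus at least two (at least three for $\on{SL}_2$). For every order of twisting we prove the metaplectic Betti Langlands correspondence over the locus of irreducible local systems. The automorphic category is the category of modules over an Azumaya algebra. We compute the degree of this algebra and show that it is generically a division algebra. In particular, Hecke eigen-sheaves exist and are unique, and we find their characteristic cycles. The proof reduces to the untwisted correspondence by congruences modulo the primes dividing the order of twisting.
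\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the spectral decomposition of sheaves on $\Bun_G$ twisted by a gerbe of finite order $n$. For a torus, Lysenko \cite{L} constructed the Hecke eigen-sheaves and computed their ranks and scalar products. He left their uniqueness open, and asked whether the twisted category is equivalent to an untwisted one compatibly with Hecke functors. We treat these problems for all simple simply-connected groups, all $n$ and all irreducible eigenvalues, in the Betti setting.

For non-abelian $G$ the dual group $H$ was found by Finkelberg and Lysenko \cite{FL}, and the general framework is due to Gaitsgory and Lysenko \cite{GL}. Park \cite{P} constructed the spectral action in the Betti setting. Bogdanova \cite{B} constructed the quantum Betti Langlands functor predicted in \cite{BN} and proved non-vanishing of Whittaker coefficients. The correspondence itself is known for $n=1$ \cite{GLC}, and a de Rham version at irrational level is announced in \cite{OA}. None of these works determines the Hecke eigen-categories for $n>1$.

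Our answer involves an Azumaya algebra on the stack of irreducible $H$-local systems. This agrees with the conjecture of \cite{BN}, since quantized character varieties at roots of unity are generically Azumaya \cite{GJS}; see \cite{Div} for their index. We do not use these algebras or compare ours with them. We do not treat reducible eigenvalues or curves in positive characteristic.

The main idea is that a twisting of $\ell$-power order disappears modulo $\ell$. The reduction of the twisted category is thus a less twisted category, on which the Hecke functors act through an inseparable isogeny of dual groups. The degree of this isogeny gives the rank of our algebra. It also divides the rank of every module. Taken over all $\ell\mid n$, the two facts force a division algebra. To carry this out we prove a finiteness theorem with integral coefficients and a duality theorem in any characteristic of coefficients.

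Several tools are adapted from other works. Lemma~\ref{micro} is a variant of the Hecke criterion for nilpotence in \cite{A1}. Proposition~\ref{dual} is modelled on \cite{A2}, and Lemma~\ref{clean} is a twisted form of a result from \cite{G,S,C}. The Smith theory of Section~\ref{s:cusp} is that of \cite{T}. Lemma~\ref{anchor} is close to the commutator relations of \cite{LW}. The use of the fundamental group of the moduli of local systems comes from the last part of \cite{GLC}.

\section{Main results}

\subsubsection{Notations}
Let $X$ be a smooth projective connected curve over $\CC$ of genus $g\ge2$, and $\Gamma=\pi_1(X)$. Let $G$ be simple and simply-connected, with center $Z$, maximal torus $T$ and coweight lattice $\Lambda$. If $G=\on{SL}_2$, assume $g\ge3$. Set $d=\dim\Bun_G$. Let $\kappa$ be the invariant form on $\Lambda$ with $\kappa(\alpha,\alpha)=2$ for short coroots $\alpha$, and $L$ the corresponding generator of $\on{Pic}(\Bun_G)$.

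Sheaves are complexes of sheaves in the analytic topology, and functors are derived. A complex is \emph{weakly constructible} if on each chart its cohomology sheaves are locally constant along an algebraic stratification. It is \emph{constructible} if moreover it is locally bounded with finitely generated stalks. A complex on $X\times S$ is \emph{$X$-lisse} if it is locally constant along $X$.

\subsubsection{}
Let $\zeta\in\CC^*$ have order $n$. Let $\cC_\zeta$ be the category of sheaves of $\CC$-vector spaces on $\Bun_G$, twisted by the gerbe $\zeta^{c_1(L)}$, with singular support in the global nilpotent cone $\Nilp$. Set
$$
\Ls=\{\mu\in\Lambda\mid\kappa(\mu,\Lambda)\subset n\ZZ\},\qquad e=[\Lambda:\Ls],\qquad n_\alpha=\frac n{\gcd(n,\kappa(\alpha,\alpha)/2)}.
$$
The dual group $H$ has weight lattice $\Ls$ and roots $n_\alpha\alpha$. Let $\gh$ be its Lie algebra and $Y$ the stack of Betti $H$-local systems on $X$. We fix a square root of the canonical bundle, which trivializes the dual gerbe of \cite{GL}.

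By \cite{P}, the Hecke functors extend to an action of $\QCoh(Y)$ on $\cC_\zeta$. For $\sigma\in Y(\CC)$ the category of \emph{$\sigma$-Hecke eigen-sheaves} is the fibre $\cC_\sigma=\cC_\zeta\otimes_{\QCoh(Y)}\on{Vect}$. Let $Y^{irr}\subset Y$ classify local systems with no reduction to a proper parabolic. It is a smooth Deligne--Mumford stack of dimension $2d$. Set
\begin{equation}\label{N}
N=e^g\prod_{\alpha>0}n_\alpha^{2g-2}\Big/\prod_{\alpha\ \mathrm{simple}}n_\alpha .
\end{equation}

\begin{Th}\label{main}
There is an Azumaya algebra $\cA$ of rank $N^2$ on $Y^{irr}$ and a $\QCoh(Y^{irr})$-linear equivalence
$$
\cC_\zeta\otimes_{\QCoh(Y)}\QCoh(Y^{irr})\iso\QCoh(Y^{irr},\cA)
$$
taking the perverse t-structure to the standard one. The center $Z(H)$ acts trivially on $\cA$. Over the function field of each component of the coarse moduli space, $\cA$ is a division algebra.
\end{Th}

\begin{Th}\label{eigen}
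Let $\sigma\in Y^{irr}(\CC)$.\\
(i) One has $\cC_\sigma\iso\on{Vect}$. The generator $\cK_\sigma$ is a constructible cuspidal perverse sheaf.\\
(ii) Exactly $|Z(H)|$ characters $\chi$ of $Z$ occur in $\cK_\sigma$. The characteristic cycle of the $\chi$-part is $N$ times that of an untwisted eigen-sheaf with irreducible eigenvalue and central character $\chi$. Its multiplicity at the Kostant point of $\Nilp$ is $N$.\\
(iii) As a graded space, $\Ext^\bullet(\cK_\sigma,\cK_\sigma)\iso\CC[\Aut\sigma]\otimes\wedge^\bullet H^1(X,\gh_\sigma)$.
\end{Th}

Parts (ii) and (iii) are the non-abelian counterparts of the rank $e^g$ and of the scalar product formula in \cite{L}. The Betti analog of Lysenko's question has a negative answer.

\begin{Cor}\label{no}
If $n>1$, the category in Theorem~\ref{main} is not $\QCoh(Y^{irr})$-linearly equivalent to $\QCoh(Y^{irr})$. So $\cC_\zeta$ is not $\QCoh(Y)$-linearly equivalent to the untwisted automorphic category of the group dual to $H$.
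\end{Cor}

The proofs are completed in Section~\ref{s:end}.

\section{Preliminaries}

\subsection{Lattices}
Write $\bar H$ and $H_{sc}$ for the adjoint and simply-connected forms of $H$. Their weight lattices are $\Ls_r=\bigoplus\ZZ n_{\alpha_i}\alpha_i$ and $\Ls_w=\bigoplus\ZZ n_{\alpha_i}\omega_i$. Here $\alpha_i$ are the simple coroots, and the fundamental coweights $\omega_i$ form a basis of the coweight lattice $\Lambda_{ad}$ of $G_{ad}$. Identify $Z=\Lambda_{ad}/\Lambda$.

\begin{Lm}\label{lat}
One has $\Ls=\Lambda\cap\Ls_w$. The map $\lambda\mapsto\kappa(\lambda)/n$ identifies $\Ls/\Ls_r$ with the group of characters of $Z$ trivial on $\Ls_w/\Ls$.
\end{Lm}
\begin{proof}
We have $\kappa(\alpha_i)=\frac12\kappa(\alpha_i,\alpha_i)\check\alpha_i$, where $\check\alpha_i$ is the simple root. This gives the first claim. It also shows that, for $\lambda\in\Lambda$, $\kappa(\lambda)/n$ is in the root lattice if and only if $\lambda\in\Ls_r$. So the map is injective. Its image is trivial on $\Ls_w$, and has the required order because $[\Ls_w:\Ls_r]=|Z|$.
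\end{proof}

\subsection{Nilpotent sheaves}

\subsubsection{}
Let $\cB$ be the rigidification of $\Bun_G$ along $Z$. It is a finite \'etale cover of a component of $\Bun_{G_{ad}}$, and $L$ descends to it. We have $\cC_\zeta=\bigoplus_\chi\cC^\chi_\zeta$, the sum over characters of $Z$. Here $\cC_\zeta^\chi$ consists of nilpotent sheaves on $\cB$ twisted by $\zeta^{c_1(L)}$ and by the image under $\chi$ of the gerbe $\Bun_G\to\cB$. The Hecke functor of highest weight $\lambda$ shifts $\chi$ by $\pm\kappa(\lambda)/n$.

This description of $\cC^\chi_\zeta$ makes sense over other coefficient rings. Let $O$ be a complete discrete valuation ring of mixed characteristic $(0,\ell)$ containing $\zeta$ and the values of $\chi$. The coefficient ring $k$ will be $O$ or a field over $O$. We fix $\chi$ and write $\cC_k$, or $\cC$, for the resulting category.

\subsubsection{}\label{ss:KS}
We recall some facts valid for any coefficients (\cite{KS}, Chapters VIII and X; \cite{Sch}). Let $\Sigma$ be a closed conic algebraic Lagrangian. Sheaves with singular support in $\Sigma$ are weakly constructible. They are stable under limits, colimits, perverse truncations and perverse subquotients. Suppose the graph of $df$ meets $\Sigma$ at an isolated point $\xi$. Then the stalk of the vanishing cycles $\phi_f$ at this point is t-exact and commutes with limits and colimits. It is nonzero on a perverse sheaf $F$ if and only if $\xi\in SS(F)$.

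For each component $\xi$ of $\Nilp$ pick a t-exact microstalk functor at a smooth point of it. It is corepresented by a compact connective object $\cP_\xi\in\cC$. These objects generate $\cC$ and commute with change of coefficients. The letter $\cP$ denotes a finite sum of them, and $\Hom$, $\End$ refer to degree zero. The embedding of $\cC$ into all twisted sheaves has a left adjoint $\Pi$.

\subsection{Hecke functors}
Let $\Sat_k$ be the category of $k$-flat twisted perverse sheaves on $\Gr_G$ equivariant under $G_{ad}[[t]]\rtimes\Aut\CC[[t]]$. By \cite{FL} and Lemma~\ref{lat}, $\Sat_\CC=\Rep(\bar H)$. Each object of the latter has a lattice in $\Sat_O$. An object $W\in\Sat_k$ gives a functor $\He_W$ from sheaves on $\cB$ to sheaves on $X\times\cB$. Write $\He_{W,x}$ for its fibre at $x$. We use the following.

\smallskip\noindent
(H1) Convolution and fusion make $\Sat_k$ a rigid symmetric monoidal category. The weight functors give an exact faithful tensor functor to free $k$-modules \cite{MV,FL}. Write $\dim W$ for the rank of the image of $W$.

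\smallskip\noindent
(H2) If $F$ is nilpotent then $\He_WF$ is $X$-lisse with nilpotent fibres \cite{NY,P}.

\smallskip
The references treat either untwisted sheaves or coefficients of characteristic zero. Their proofs of (H1) and (H2) rest on semismallness, dimensions of semi-infinite orbits and estimates of singular supports. None of these depends on the twisting or on $k$. They are also local on $X$, so they apply to any reductive group scheme over $X$, with a fibre functor symmetric up to signs. We never need to identify the Tannakian group of $\Sat_O$ or of its reduction.

For $r\in k[\Gamma]$ let $t_{W,r}$ be the endomorphism of the identity of $\cC$ given by
\begin{equation}\label{trace}
F\to\He_{W^*,x}\He_{W,x}F\xrightarrow{\ \He_{W^*,x}(r)\ }\He_{W^*,x}\He_{W,x}F\to F .
\end{equation}
Like any excursion operator, it depends only on the character of $W$ as a function on the Tannakian group. So it is additive in $W$, and depends only on the ranks of the weight spaces of $W$. Thus the polynomial ring
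$$
\TT=O[\,t_{V,\gamma}\mid V\in\on{Irr}(\bar H),\ \gamma\in\Gamma\,]
$$
acts on the identity of $\cC$. Any $\bar H$-valued homomorphism of $\Gamma$ gives a character of $\TT$ by taking traces in Weyl modules.

Fix $x_0\in X$ and set $X^\circ=X-x_0$. If $\dim W=m$, then (H1) gives a tensor functor $\Rep(\GL_m)\to\Sat_k$. The group $\pi_1(X^\circ)$ is free. By (\cite{FS}, X.3), $\cC$ is therefore acted on by the subcategory of $\on{Perf}(\GL_m^{2g}/\GL_m)$ generated by representations. This has the following consequence.

\smallskip\noindent
(H3) The category $\cC$ is linear over the finitely generated ring $R_W=k[\GL_m^{2g}]^{\GL_m}$. The monodromy of $\He_W$ over $X^\circ$ factors through the finite $R_W$-algebra $\cR_W=(\on{Mat}_m\otimes k[\GL_m^{2g}])^{\GL_m}$.

\smallskip
By \cite{D}, $R_W$ is generated by coefficients of characteristic polynomials. These act as the operators $t_{\wedge^iW,\gamma}$, which come from $\TT$.

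\section{Finiteness}

Fix $W=\bigoplus_iW_i\in\Sat_k$, where $W_i$ comes from a lattice in the irreducible representation of highest weight $n|Z|\omega_i$. Let $X'$ be $X$ or $X^\circ$, and $S$ a smooth stack of parameters.

\begin{Lm}\label{micro}
Let $u\colon F\to F'$ be a map of weakly constructible complexes on $S\times\cB$. Assume that over $X'$ the map $\He_W(u)$ factors through an $X'$-lisse complex. Then the image $I$ of $\pH^j(u)$ has singular support in $T^*S\times\Nilp$.
\end{Lm}
\begin{proof}
We omit $S$, which is carried along unchanged. Suppose $(E,A)\in SS(I)$ and $A(x)$ is not nilpotent for some $x\in X'$. Let $M$ be the centralizer of the semisimple part of $A(x)$. On the formal disc at $x$ the Higgs bundle $(E,A)$ reduces to $M$. Some conjugate $\lambda$ of some $n|Z|\omega_i$ is central in $M$ and has $\langle\lambda,A(x)\rangle\ne0$. The field $A$ is regular on $E'=E(-\lambda x)$.

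Let $p$ be the point $(x,E',E)$ of the Hecke stack. Near $p$ this stack is smooth, and the kernel $W_i$ is a shifted local system of rank one. The Hecke correspondence at $p$ takes $(E,A)$ to the covector
$$
\eta=(\pm\langle\lambda,A(x)\rangle,A)\in T^*_{(x,E')}(X\times\cB),
$$
see \cite{NY}. A nearby point of the Hecke stack gives the same $\eta$ only if it is a modification of $E'$ on which $A$ is regular. Such modifications lie in $\Gr_M$, because $\on{ad}A(x)$ is invertible on $\mathfrak g/\mathfrak m$. The point $t^\lambda$ is isolated in $\Gr_M\cap\overline\Gr{}^\lambda$, because all other coweights in its component of $\Gr_M$ are longer than $\lambda$.

Let $\Sigma$ be a conic Lagrangian containing $SS(F)$ and $SS(F')$. Choose a function $f$ on a chart of $X\times\cB$ such that $df$ meets the Hecke transform of $\Sigma$ at the isolated point $\eta$. By the above, $p$ is an isolated characteristic point of the pull-back of $f$. Let $\phi_p$ be the functor of vanishing cycles at $p$. By proper base change, $\phi_p$ is a direct summand of the stalk of $\phi_f\He_{W_i}$. The latter kills the map $u$, because $\eta$ has a nonzero component along $X$. Since $\phi_p$ is t-exact up to a shift, $\phi_p(I)=0$. This contradicts Section~\ref{ss:KS}.
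\end{proof}

Taking $u=\on{id}$, we see that any weakly constructible Hecke eigen-sheaf is nilpotent.

\subsubsection{}\label{ss:plus}
Let $R$ be a commutative $k$-algebra, and $\cR$ an $R$-algebra with a homomorphism $\pi_1(X')\to\cR^*$. For a sheaf of $R$-modules $\cG$ on $X'\times S\times\cB$ there is a universal map $\cG\to\on{Loc}(\cG)$ to a local system of $\cR$-modules along $X'$. The fibre of $\on{Loc}(\cG)$ is $\RG_c(X',\cR\otimes_R\cG)[2]$, where $\cR$ is viewed as a local system. Write $\He_W^L$ for the left adjoint of $\He_W|_{X'}$. For $F$ on $S\times\cB$ set
$$
C(F)=\on{fib}(\He_WF\to\on{Loc}\He_WF),\qquad F^+=\on{cone}(\He_W^LC(F)\to F).
$$
By adjunction:
\begin{itemize}
\item[(a)] the map $\He_WF\to\He_WF^+$ factors through $\on{Loc}\He_WF$;
\item[(b)] if $\He_WF'$ is a local system of $\cR$-modules, then any map $F\to F'$ extends to $F^+$.
\end{itemize}
The operation $F\mapsto F^+$ preserves weak constructibility. If $R$ is regular and $\cR$ is finite over $R$, it preserves constructibility over $R$.

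\begin{Pp}\label{fin}
The algebra $\End(\cP)$ is finite over $R_W$, hence over $\TT\otimes k$.
\end{Pp}
\begin{proof}
Choose a polynomial ring $R$ mapping onto $R_W$. Take $X'=X^\circ$ and $\cR=\cR_W$. By (H3), each object of $\cC$ is a sheaf of $R$-modules. Call it \emph{good} if on each quasi-compact open its perverse cohomologies are unions of $R$-constructible subobjects. Good objects are stable under retracts, cones and filtered colimits. For cones we use that $\Ext^1$ out of a constructible object commutes with filtered colimits of nilpotent perverse sheaves.

The objects $Q=\Pi(y_!k)$, for $y\colon\on{pt}\to\cB$, generate $\cC$. Set $F_0=y_!R$, $F_{i+1}=F_i^+$ and $F_\infty=\varinjlim F_i$. By (b), the map $F_0\to Q$ extends to an $R$-linear map $F_\infty\to Q$. By (a) and Lemma~\ref{micro}, each system $(\pH^jF_i)_i$ is ind-isomorphic to a system of nilpotent $R$-constructible sheaves. So $F_\infty$ is nilpotent, and $y_!k\to F_\infty$ factors through $Q$. The composition $Q\to F_\infty\to Q$ is the identity. Hence the $R$-linear maps $\pH^jF_\infty\to\pH^jQ$ are onto, and $Q$ is good.

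Thus all objects are good. The sheaf $\pH^0\cP$ is generated by finitely many elements of its microstalks. So it is $R$-constructible, and its microstalks are finite over $R$.
\end{proof}

\section{Duality for cuspidal sheaves}

In this section $k$ is an algebraically closed field and $K\in\cC$ is constructible and perverse.

\subsubsection{}\label{ss:safe}
Call $K$ \emph{cuspidal} if its $!$-constant term $\CT_PK$ vanishes for every proper parabolic $P$. Such $K$ is extended by zero from a quasi-compact open that does not depend on $K$ (\cite{DG}, Proposition 1.4.6).

Let $\pi\colon\cB'\to\cB$ be the bundle of frames in the fibre at $x_0$ of the adjoint bundle. Call $K$ \emph{safe} if the Chern classes of $\pi$ act nilpotently on $K$. By Quillen's theorem \cite{Q}, for $K$ with quasi-compact support this can be checked as follows. For each point $y$, and each $A\subset\Aut(y)$ which is a torus if $\on{char}k=0$ and an elementary abelian $\ell$-group if $\on{char}k=\ell$, the ideal $H^{>0}(BA)$ must act nilpotently on $K_y$. For finite $A$ this says that $K_y$ is perfect over $k[A]$.

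Suppose $K$ is cuspidal and safe. On $\cB\times\cB$ consider sheaves with the inverse twisting on the first factor, and set
$$
\Theta(\cG)=p_{1*}\cHom(p_2^*K,\cG).
$$
Up to a shift, $\pi_!\pi^*K$ is the Koszul complex of $K$ on the Chern classes. So $K$ lies in the thick subcategory it generates. The stabilizers of $\cB'$ are unipotent. It follows that $\Theta$ has finite amplitude on weakly constructible complexes. It also commutes with colimits of complexes weakly constructible for a fixed stratification. For the same reason $K$ is compact in $\cC$.

\begin{Lm}\label{clean}
One has $\Theta(\Delta_!k)\iso\DD K[-2d]$.
\end{Lm}
\begin{proof}
By Verdier duality it suffices to show that $p_{1!}(p_2^*K\otimes\Delta_*k)\iso K$. Pull back to $\cB\times\cB$ Drinfeld's compactification of the diagonal of $\Bun_{G_{ad}}$ \cite{S,C}. We get $\Delta=\bar\Delta j$, with $j$ open and $\bar\Delta$ proper. A point of the compactification is a pair $(E_1,E_2)$ with a generically nondegenerate section of the associated Vinberg semigroup, up to scaling. Each boundary stratum is pulled back from
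$$
\Bun_{P^-}\times_{\Bun_M}\mathcal H^+_M\times_{\Bun_M}\Bun_P ,
$$
where $P$ is proper and $\mathcal H^+_M$ is a stack of modifications of $M$-bundles.

We claim that on this stratum $j_*k$ is locally constant along the fibres of $\Bun_P\to\Bun_M$. Work on the open where the section is nondegenerate at a given point $x$. Add trivializations of $E_1,E_2$ on the formal disc at $x$ in which the section is the standard one $s(a)$, $a\in\mathbb A^{\on{rk}G}$. Let $U$ be the unipotent radical of $P$. An element $u\in U((t))$ acts by regluing $(E_1,E_2)$ by $(\on{Ad}_{s(a)}u,u)$. This action preserves the open stratum, where our sheaf is a local system. So $j_*k$ is locally constant along the orbits. On the $P$-stratum $\on{Ad}_{s(a)}u=1$, and $U((t))$ is transitive on the fibres of $\Bun_P\to\Bun_M$. This proves the claim.

These fibres are contractible, and the integral of $K$ over each of them vanishes. So the boundary contributes zero. The open stratum contributes $K$.
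\end{proof}

\begin{Pp}\label{dual}
Let $K$ be cuspidal and safe. For $K'\in\cC$ one has
$$
\RHom(K,K')\iso\RG_c(\cB,\DD K\otimes K')[-2d].
$$
If $K'$ is perverse, then $\Ext^i(K,K')=0$ for $i>2d$.
\end{Pp}
\begin{proof}
Apply Section~\ref{ss:plus} with $X'=X$, $R=k$ and $\cR=k[\Gamma]$. Since $X$ is aspherical, $\on{Loc}$ is the localization onto $X$-lisse complexes. So $C(F)=0$ for nilpotent $F$. For any $F$ and any local system $\cE$ on $X$ we have
\begin{equation}\label{orth}
\RG(X,\cE\otimes C(F))=0.
\end{equation}
Start from $\cG_0=\Delta_!k$ and apply $F\mapsto F^+$ alternately in the two variables. We get a sequence $\cG_i$ with colimit $\cG_\infty$. By Lemma~\ref{micro}, each system $(\pH^j\cG_i)_i$ is ind-isomorphic to a system with singular support in $\Nilp\times\Nilp$. So $\cG_\infty$ has such singular support. By Section~\ref{ss:safe}, $\Theta(\cG_\infty)=\varinjlim\Theta(\cG_i)$.

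All the maps $\Theta(\cG_i)\to\Theta(\cG_{i+1})$ are isomorphisms. Consider a step in the second variable. As $X$ is proper, $\He^L_W$ is also right adjoint to $\He_W$ up to a shift. The complex $\He_WK$ is a finite extension of complexes $\cE\boxtimes F$ with $\cE$ of finite rank. So (\ref{orth}) gives $\Theta(\He_W^LC(\cG_i))=0$. A step in the first variable commutes with $\Theta$. It does not change $\Theta(\cG_i)$, which by induction is the nilpotent sheaf $\DD K[-2d]$. Thus $\Theta(\cG_\infty)\iso\DD K[-2d]$.

Set $\Theta'(\cG)=p_{2!}(p_1^*K'\otimes\cG)$. This functor commutes with all colimits. A step in the first variable does not change $\Theta'(\cG_i)$, by (\ref{orth}) and (H2) for $K'$. Neither does a step in the second variable, because $\Theta'(\cG_i)=K'$ is nilpotent. Thus $\Theta'(\cG_\infty)\iso K'$.

View $\cG_\infty$ as a sheaf on the first factor with values in $\cC$. The functor $\RHom(K,-)$ on $\cC$ commutes with all limits and colimits, hence with sheaf operations in the first factor. So
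$$
\RHom(K,\Theta'(\cG_\infty))\iso\RG_c(\cB,K'\otimes\Theta(\cG_\infty)),
$$
which is the first claim. The dual of $\RG_c(\cB,\DD K\otimes K')$ is $\RHom(K',K)$. For perverse $K'$ it is in degrees $\ge0$, and the second claim follows.
\end{proof}

\section{Cuspidality and safety}\label{s:cusp}

\subsection{Localization functors}
Let $k$ be an algebraically closed field. We use two functors $\Phi$, attached to a nontrivial subgroup $A\subset G_{ad}$ with centralizer $G_A$.

If $A=\mathbb G_m$, let $\Phi=\CT_P$ for the corresponding parabolic.

If $\on{char}k=\ell$ and $A$ is an elementary abelian $\ell$-group, restrict to the $A$-fixed locus of $\cB'$ and take Tate cohomology of $A$. The components that we use classify $G_A$-bundles with a frame and a lifting to $\cB$. The result has constructible cohomology in each degree. Its stalk at $y$ vanishes if and only if the original stalk is perfect over $k[A]$. We apply this $\Phi$ only to sheaves whose stalks are perfect over all elementary abelian groups of smaller rank. Hecke functors preserve this condition (\cite{T}).

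Both functors have the following properties.

\smallskip\noindent
($\Phi$1) \emph{$\Phi$ preserves nilpotence.} Indeed, $A$ acts on the smooth scheme of bundles with a deep level structure at $x_0$. There $\Phi$ is hyperbolic localization or Smith localization. Both commute with vanishing cycles of invariant functions \cite{R,T}. A test function on the fixed locus extends locally to an invariant one, and its differential is the same Higgs field.

\smallskip\noindent
($\Phi$2) \emph{Over $X^\circ$, the functor $\Phi\He_W$ has a finite filtration by shifts of functors $\He_{W'}\Phi$. Here the $W'$ are simple spherical perverse sheaves on $\Gr_{G_A}$, supported in the support of $W$.} For $\CT_P$ this is base change along the semi-infinite strata. In the second case the non-fixed part of $\Gr_G$ has a perfect contribution, and one filters the restriction of $W$ to the fixed part. If $G_A$ is disconnected, one first passes to the cover of $X^\circ$ given by the $\pi_0(G_A)$-torsor.

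\subsection{The two criteria}

\begin{Pp}\label{c0}
Let $k=\CC$. Let $K\in\cC$ be constructible and perverse, and suppose $\TT$ acts on it by the character of an irreducible $\sigma$. Then $K$ is cuspidal and safe.
\end{Pp}
\begin{proof}
Let $P$ be proper with Levi $M$. The semi-infinite filtration on $\CT_P\He_V$ is functorial in $V$ and compatible with fusion. Its associated graded is $\He_{\on{Res}V}\CT_P$, where $\on{Res}$ is restriction to the dual Levi subgroup of $H$ (\cite{GL}, Section 5; \cite{L2}). So all maps in (\ref{trace}) become filtered, and their composition equals its associated graded. That is, $\CT_P(t_{V,\gamma})=t_{\on{Res}V,\gamma}$.

Suppose $\CT_PK\ne0$. By ($\Phi$1), the spectral action \cite{P} for $M$ and the Nullstellensatz, there is a local system $\sigma_M$ for the dual Levi such that $\gh_{\sigma_M}$ and $\gh_\sigma$ have the same traces. The first has a trivial summand. The second is semisimple with $H^0=0$. This is a contradiction, so $K$ is cuspidal.

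Let $A\subset\Aut(y)$ be a torus and $0\ne a\in\on{Lie}A$. Take a generic cocharacter of the smallest subtorus whose Lie algebra contains $a$, and let $P$ be its parabolic. The weights of $A$ along the fibre of $\Bun_P\to\Bun_M$ through $y$ do not vanish on $a$. By the localization theorem, $K_y$ and $(\CT_PK)_y=0$ agree up to a shift after localizing $H^\bullet(BA)$ at $a$. So $K$ is safe.
\end{proof}

\begin{Lm}\label{CH}
Let $F$ be a simple constructible nilpotent perverse sheaf and $W'$ a simple spherical sheaf, for any reductive group scheme over a curve. Then each irreducible constituent of the monodromy of $\He_{W'}F$ has rank at most $m=\dim W'$.
\end{Lm}
\begin{proof}
By (H1), a signed sum of all permutations vanishes on the $(m+1)$-th convolution power of $W'$. Compose it with $r_1\otimes\dots\otimes r_m\otimes1$, where the $r_i$ lie in the group algebra, and take the trace over the first $m$ factors. Traces act on $F$ by scalars. So $\sum_{w\in S_m}\pm r_{w(1)}\cdots r_{w(m)}$ acts as a linear combination of shorter products of the $r_i$. On an irreducible constituent of rank greater than $m$, let $r_i$ act as the matrix unit $E_{i,i+1}$. Then $E_{1,m+1}$ is a combination of shorter products, which is absurd.
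\end{proof}

\begin{Pp}\label{cl}
Let $\on{char}k=\ell$. Let $K\in\cC$ be constructible and perverse, and suppose $\TT$ acts on it by the character of some $\sigma\colon\Gamma\to\bar H(k)$ with dense image. Then $K$ is cuspidal and safe.
\end{Pp}
\begin{proof}
It suffices to show that $\Phi K=0$, first for constant terms and then for elementary abelian groups by induction on the rank. Let $b$ and $b_A$ be the numbers of positive roots of $G$ and $G_A^\circ$, so $b_A<b$.

Let $V$ be the Weyl module of $\bar H$ of highest weight $\ell(\ell^s-1)\rho_H$. Let $W$ be the reduction of a lattice in the corresponding spherical sheaf. The simple head $V_0$ of $V$ is a Frobenius twist of a Steinberg module, so $\dim V_0=\ell^{sb}$. The sheaves $W'$ in ($\Phi$2) have highest weights of size $O(\ell^s)$. Counting Mirkovi\'c--Vilonen cycles gives $\dim W'=O(\ell^{sb_A})$. By ($\Phi$1), ($\Phi$2) and Lemma~\ref{CH}, for large $s$ all constituents of the monodromy of $\Phi\He_WK$ have rank less than $\dim V_0$. By (H3) and the Cayley--Hamilton theorem, they are constituents of $V\circ\sigma$.

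As $\sigma$ is dense, there is $r\in k[\Gamma]$ that acts on $V_0$ as a projector of rank one and kills the other constituents of $V$. Then $r$ is locally nilpotent on each cohomology sheaf of $\Phi\He_{W,x}K$. By ($\Phi$2), the same holds for $\Phi\He_{W^*,x}\He_{W,x}K$. On the other hand, $t_{W,r^j}=1$ on $K$ for all $j\ge1$. Applying $\Phi$ to (\ref{trace}) gives $\Phi K=0$.
\end{proof}

\section{The category over irreducible local systems}

In this section $k=\CC$ and $\cC=\cC_\zeta$. We localize over affine opens of the coarse space of $Y^{irr}$; this is t-exact. By Proposition~\ref{fin}, a simple object of the heart is constructible and is killed by the ideal of a point $\sigma$.

\begin{Lm}\label{exact}
Over $Y^{irr}$ the functors $\He_{V,x}$, $V\in\Rep(H)$, are t-exact.
\end{Lm}
\begin{proof}
Let $K$ be simple with parameter $\sigma$. Pick $V_0$ containing all irreducible representations of the finite group $\Aut\sigma$. Near $\sigma$ the vector bundle attached to any $V$ is a summand of a sum of copies of the one attached to $V_0$. So the amplitude of $\He_{V,x}K$ is bounded independently of $V$.

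By the decomposition and hard Lefschetz theorems for semisimple perverse sheaves \cite{M}, $\He_{V,x}K$ is a sum of shifted simple sheaves, symmetric about degree zero. Let $a\ge0$ be maximal such that $K'[a]\oplus K'[-a]$, or $K'$ if $a=0$, is a summand for some $V$ and some simple $K'$. Adjunction gives a nonzero map $K[a]\to\He_{V^*,x}K'$. So $\He_{V^*\otimes V,x}K$ has cohomology in a degree $\le-2a$. Hence $a=0$.

The top cohomology of the compact object $\He_{V,x}\cP$ has a simple quotient. By adjunction and the above, it is in degree zero. So $\He_{V,x}$ is right t-exact. It is left t-exact as the right adjoint of $\He_{V^*,x}$.
\end{proof}

Write $\cHom(\cP,-)$ for the inner Hom with values in $\QCoh(Y^{irr})$. It is t-exact by the lemma. The sheaf $H^0\cHom(\cP,\cP)$ is coherent, by Proposition~\ref{fin} and finiteness of stabilizers.

Fix $\sigma$ and an \'etale chart $\Spec R\to Y^{irr}$ with a single point $\mathfrak m$ over $\sigma$. The base change $\cC_R$ and the fibre $\cC_\sigma$ have t-structures for which the microstalks are t-exact. A simple object $K$ of the heart of $\cC_\sigma$ has a constructible perverse underlying sheaf. As the chart is \'etale, for $K'\in\cC_\sigma$ we have
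\begin{equation}\label{sector}
\RHom_\cC(K,K')=\bigoplus_{s\in\Aut\sigma}\RHom_{\cC_R}(K,sK').
\end{equation}
The action of $\mathfrak m$ on self-extensions of $K$ defines a map
$$
a\colon\Ext^1_{\cC_R}(K,K)\to(\mathfrak m/\mathfrak m^2)^*=H^1(X,\gh_\sigma).
$$

\begin{Lm}\label{anchor}
The map $a$ is surjective.
\end{Lm}
\begin{proof}
Let $V$ be a nontrivial irreducible representation of $\bar H$ with highest weight $\lambda$. The Chern class of the ratio of the two pull-backs of $L$ to the Hecke stack gives $c\colon\He_V\to\He_V[2]$. The Hecke functor for $V\boxtimes V$ over $X^2$ is a composition of two copies of $\He_V$ in either order. Applying $c$ at $x_1$ gives two endomorphisms $c',c''$ of degree two, according as the modification at $x_1$ is made first or second.

Both come from endomorphisms of the fusion kernel, which agree off the diagonal $\Delta_X$. This kernel is locally acyclic over $X^2$. So
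$$
c'-c''=u\cup[\Delta_X]\qquad\text{for some }u\in\End_H(V\otimes V).
$$
On the family of modifications $\cO\dashrightarrow\cO(\lambda x_1+\lambda x_2)$ the two line bundles differ by $\cO(\pm\kappa(\lambda,\lambda)\Delta_X)$ (\cite{L}, Section 4.2.3). Hence $u\ne0$.

Evaluate on $K$, whose transform is $V_\sigma\boxtimes V_\sigma\boxtimes K$. Take the K\"unneth component in $H^1(X,\End V_\sigma)^{\otimes2}\otimes\End_\cC(K)$, and project the last factor to the summand $s=1$ of (\ref{sector}). The class $c''$ is pulled back from the first copy of $X$, so it contributes zero.

The class $c'$ is $\He_V(c_K)$. Only the component of $c_K$ in $H^1(X,\End V_\sigma)\otimes\Ext^1_\cC(K,K)$ contributes. The functor $\He_V$ respects (\ref{sector}), so only its summand $s=1$ matters. A self-extension $v\in\Ext^1_{\cC_R}(K,K)$ is an eigen-sheaf for the first order deformation $a(v)$ of $\sigma$. That is, $\He_V(v)=1\otimes v+a(v)\otimes1$. So the contribution of $c'$ lies in $H^1(X,\End V_\sigma)\otimes\on{Im}a$.

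View $u$ as an $H$-map $(\End V)^*\to\End V$, with image $U\ne0$. By Poincar\'e duality, the second components of the tensor $u\cup[\Delta_X]$ span $H^1(X,U_\sigma)$. Thus $H^1(X,U_\sigma)\subset\on{Im}a\subset H^1(X,\gh_\sigma)$. As $g\ge2$, every nonzero local system has nonzero $H^1$. So $U\subset\gh$, and $U=\gh$ because $\gh$ is simple.
\end{proof}

The next observation will be used twice.

\begin{Lm}\label{ss}
Consider a category generated by compact connective objects $\cP$ such that $\RHom(\cP,-)$ is t-exact and $\End(\cP)$ is finite over a central local ring. Assume the simple objects of the heart are compact and have no higher $\Ext$ between them. Then each $\cP$ is a finite sum of simple objects.
\end{Lm}
\begin{proof}
Let $Q$ be the largest semisimple quotient of $H^0\cP$; it has finite length. The fibre of $\cP\to Q$ is compact and has no maps to shifts of simple objects. If it were nonzero, its top cohomology would be finitely generated and so would have a simple quotient.
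\end{proof}

\begin{Pp}\label{sep}
On $Y^{irr}$ the complex $\cHom(\cP,\cP)$ is a vector bundle of semisimple algebras. For simple $K,K'$ in the heart of $\cC_\sigma$ one has
$$
\Ext^\bullet_{\cC_R}(K,K')\iso\Hom_{\cC_\sigma}(K,K')\otimes\wedge^\bullet H^1(X,\gh_\sigma).
$$
\end{Pp}
\begin{proof}
Choose $v_1,\dots,v_{2d}\in\Ext^1_{\cC_R}(K,K)$ mapping to a basis under $a$. Their ordered products $v_I$ give a map in $\cC_\sigma$
$$
K\otimes_RR/\mathfrak m\to\bigoplus_{I\subset\{1,\dots,2d\}}K[|I|].
$$
This is an isomorphism, as one sees on microstalks from $\Ext_R^\bullet(\CC,\CC)=\wedge^\bullet(\mathfrak m/\mathfrak m^2)^*$. Hence
$$
\Ext^\bullet_{\cC_R}(K,K')\iso\Ext^\bullet_{\cC_\sigma}(K,K')\otimes\wedge^\bullet H^1(X,\gh_\sigma).
$$
By Propositions~\ref{c0} and \ref{dual} and (\ref{sector}), the left side vanishes in degrees above $2d$, and $K$ is compact in $\cC_\sigma$. The exterior algebra reaches degree $2d$. So $\Ext^{>0}_{\cC_\sigma}(K,K')=0$. By Lemma~\ref{ss}, the derived fibre of $\cHom(\cP,\cP)$ at $\sigma$ is a semisimple algebra in degree zero.

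The same holds at non-closed points. Indeed, we may extend the coefficients to the algebraic closure of the residue field, which is isomorphic to $\CC$. A connective complex on a noetherian scheme with all derived fibres in degree zero is a flat module. Its $H^0$ is coherent, so it is a vector bundle.
\end{proof}

\section{Congruences}

\subsection{Topological types}
The \emph{type} of $\sigma\colon\Gamma\to\bar H$ is the product $\beta\in Z(H_{sc})$ of the commutators of liftings of the standard generators. Let $\mathcal X_\beta\subset\bar H^{2g}$ be the scheme of homomorphisms of type $\beta$. Let $\mathcal X^{sc}_\beta$ be its preimage in $H_{sc}^{2g}$, and $M_\beta=\mathcal X_\beta/\!/\bar H$. A character $\chi$ of $Z$ restricts to $\Ls_w/\Ls$, and so gives an element $\bar\chi\in\pi_1(H)\subset Z(H_{sc})$.

\begin{Lm}\label{type}
There are $\beta_0$ and a sign, independent of $\chi$, such that the support of $\cC^\chi_\zeta$ in $\Spec(\TT\otimes\CC)$ lies in the image of $M_{\beta(\chi)}$, where $\beta(\chi)=\beta_0\bar\chi^{\pm1}$.
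\end{Lm}
\begin{proof}
Let $G_1=(G\times T)/Z$. Its coweights are the pairs $(\lambda,\mu)\in\Lambda_{ad}^2$ with $\lambda-\mu\in\Lambda$, and $\pi_1(G_1)=\Lambda_{ad}$. The form $\kappa\oplus(-\kappa)$ is integral and even on this lattice, so our twisting extends to $G_1$. The weights of the dual group $H_1$ include $(\nu,\nu)$ for all $\nu\in\Ls_w$. So the derived group of $H_1$ is $H_{sc}$.

We may further twist at $x_0$ by any character $\psi$ of $\pi_1(G_1)$ of finite order. This multiplies the dual gerbe by the image of $\psi$ in $Z(H_1)$ \cite{GL}. By \cite{P}, the spectral parameters are then $H_1$-local systems on $X^\circ$ with central monodromy $z\psi^{\pm1}$, for a fixed $z$. The type of the induced $\bar H$-local system takes on $\nu$ the value $z(\nu,\nu)\psi(\nu)^{\pm1}$.

Consider $m\colon\Bun_G\times\Bun_T^0\to\Bun_{G_1}$. It is a $Z$-gerbe followed by a finite \'etale map. Choose $\psi_0$ for which the twisting is trivial on $BT\subset\Bun_T^0$. For $\psi\in\psi_0\Hom(Z,\CC^*)$ there is then a nonzero twisted local system $\cE_\psi$ on $\Bun^0_T$. We may take these so that multiplying $\psi$ by a character of $Z$ multiplies the action of $Z$ on $\cE_\psi$ by that character.

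Let $K\in\cC_\zeta^\chi$ be simple. For $\psi=\psi_1\chi^{\pm1}$, with $\psi_1$ fixed, the band of the $Z$-gerbe acts trivially on $K\boxtimes\cE_\psi$. So $m_!(K\boxtimes\cE_\psi)$ is a nonzero nilpotent sheaf. The functor $m_!$ commutes with the Hecke functors of $\Rep(\bar H)$. So the character of $\TT$ on $K$ comes from one of the above parameters.
\end{proof}

\subsection{Character varieties modulo $\ell$}\label{ss:char}
Let $O$ be finite over the Witt vectors of $\FF=\bar\FF_\ell$, with uniformizer $\varpi$. Identify the algebraic closure of its fraction field with $\CC$. We enlarge $O$ when needed. The schemes above are defined over $O$.

\begin{Lm}\label{geom}
The schemes $\mathcal X_\beta^{sc}$ and $\mathcal X_\beta$ are $O$-flat with geometrically integral fibres. Each fibre dominates each of the $2g$ factors. Its generic point has dense image and is a smooth point of the commutator map.
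\end{Lm}
\begin{proof}
It suffices to treat $\mathcal X^{sc}_\beta$. By the formula of Frobenius, its number of $\FF_q$-points is $|H_{sc}(\FF_q)|^{2g-1}\sum_\tau\tau(\beta)\tau(1)^{1-2g}$, the sum over irreducible characters. By \cite{LS}, $\sum_\tau\tau(1)^{-s}\to1$ as $q\to\infty$, for $s\ge2$. All components have dimension at least $(2g-1)\dim H$. By the Lang--Weil estimate in all characteristics, the fibres are geometrically irreducible complete intersections. Flatness follows.

We may choose one pair of generators generically and solve the relation using another pair, as regular semisimple elements are commutators. This gives dominance, and points with dense image. Density means that all simple modules remain irreducible. Each of these conditions is open, so the generic point is dense. There the cokernel of the differential of the commutator map is the space of coinvariants of $\on{Lie}H_{sc}$, which is zero. So the fibres are reduced.
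\end{proof}

Near a dense point, $\mathcal X_\beta\to M_\beta$ is an $\bar H$-torsor. So the local ring $\cO_\beta$ of $M_\beta$ at the generic point of its special fibre is a discrete valuation ring with uniformizer $\varpi$. Its residue field $F_\beta$ has transcendence degree $2d$.

The map $M_\beta\to\Spec\TT$ is finite, because a finite homomorphism of reductive groups over $O$ induces a finite map of character varieties \cite{Co}. Let $\gp_\beta\subset\TT$ be the kernel of $\TT\to F_\beta$.

In any characteristic, two dense homomorphisms with the same character of $\TT$ are conjugate. Indeed, the closure of their joint image is a proper subgroup of $\bar H\times\bar H$. Its two projections are bijective isogenies that agree on all characters, so they differ by an inner automorphism. In particular, $\TT$ generates the field $\CC(M_\beta)$.

\subsection{The congruence}
Fix $\chi$ and set $\beta=\beta(\chi)$. Let $B_\zeta(\cP)$ be the localization of $\End(\cP)$, computed in $\cC^\chi_\zeta$, at the generic point of $M_{\beta,\CC}$. By Proposition~\ref{sep}, it is a semisimple algebra over $\CC(M_\beta)$. Dimensions below are taken over this field. Set
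$$
\delta(n)=\prod_{\alpha\ \mathrm{simple}}n_\alpha\cdot\prod_{\text{all }\alpha}n_\alpha,\qquad D(n)=\delta(n)^{2g-2}.
$$

Let $\zeta'$ be the prime-to-$\ell$ part of $\zeta$, of order $n'$. A prime marks objects attached to $(\zeta',\chi)$. The number $D_\ell=D(n)/D(n')$ is the $\ell$-part of $D(n)$. Since $\zeta\equiv\zeta'\bmod\varpi$, the two twistings give the same category $\cC_\FF$.

Each $n_\alpha/n'_\alpha$ is a power of $\ell$. So the inclusion $\Ls_r\subset\Lambda'^\sharp_r$ defines a purely inseparable isogeny $\varphi\colon\bar H'_\FF\to\bar H_\FF$ of degree $\delta=\delta(n)/\delta(n')$. Its lifting to the simply-connected groups has the same degree. It induces a field extension
\begin{equation}\label{deg}
\varphi^*\colon F_{\varphi(\beta')}\to F'_{\beta'}\quad\text{of degree}\quad\delta^{2g}\cdot\delta^{-1}\cdot\delta^{-1}=D_\ell .
\end{equation}
The first factor is the degree of $\varphi^{2g}$. The second appears because the preimage of $\mathcal X_{\varphi(\beta')}$ has multiplicity $\delta$ along $\mathcal X'_{\beta'}$, the commutator map being smooth there. The third comes from the quotient by conjugation.

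The character of any $V\in\Rep(\bar H)$ is an integral combination of characters of $\bar H'$. This defines a map $\TT\to\TT'$. Modulo $\varpi$ it is compatible with $\varphi^*$. It is also compatible with the two actions on $\cC_\FF$, as $t_{W,\gamma}$ depends only on the weights of $W$.

\begin{Pp}\label{cong}
Assume $B_{\zeta'}(\cP)\ne0$. Then $B_\zeta(\cP)$ is obtained by extension of scalars from a finite free $\cO_\beta$-algebra $B$ with the following properties.\\
(i) $B$ contains every central element of $B[1/\varpi]$ integral over $\cO_\beta$.\\
(ii) $B/\varpi$ is a semisimple $F'_{\beta'}$-algebra of dimension $\dim B_{\zeta'}(\cP)$. One has $F_\beta=F_{\varphi(\beta')}$, and this field acts through $\varphi^*$.\\
(iii) $\dim B_\zeta(\cP)=D_\ell\dim B_{\zeta'}(\cP)$, and $D_\ell$ divides the dimension of every finite $B_\zeta(\cP)$-module.
\end{Pp}
\begin{proof}
Set $\gp'=\gp'_{\beta'}$. Its preimage in $\TT$ is $\gp=\gp_{\varphi(\beta')}$.

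\Step1 \emph{The localization $\cC_{\FF,\gp}$ is semisimple.} Let $K,K'$ be simple objects of its heart. By Proposition~\ref{fin}, they are killed by $\gp$, and their microstalks are finite over the residue field of $\gp$. This field is finite over a subfield $F_1=\FF(t_1,\dots,t_{2d})$, with $t_i\in R_W$ algebraically independent. By (H3), $\cC_{\FF,\gp}$ is $F_1$-linear. So $K$ and $K'$ are constructible sheaves of $F_1$-vector spaces.

Over $\bar F_1$, the ring $\TT$ acts on each simple subquotient of $K$ by the character of a dense homomorphism, by Lemma~\ref{geom}. By Proposition~\ref{cl}, these subquotients are cuspidal and safe. They are supported on a fixed quasi-compact open, so there are finitely many. By Section~\ref{ss:safe} and Proposition~\ref{dual}, $K$ is compact in $\cC_{F_1}$, and $\Ext^i_{\cC_{F_1}}(K,K')=0$ for $i>2d$.

Now $K$ is the Koszul complex of $K\otimes_\FF F_1$ on the elements $t_i\otimes1-1\otimes t_i$. Since $\cC_{\FF,\gp}$ is $F_1$-linear, this gives
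$$
\RHom_{\cC_{F_1}}(K,-)\iso\RHom_{\cC_\FF}(K,-)\otimes\bigoplus_j\wedge^j(\FF^{2d})[-j]
$$
on $\cC_{\FF,\gp}$. So $K$ is compact in $\cC_{\FF,\gp}$, and $\Ext^{>0}_{\cC_\FF}(K,K')=0$. By Lemma~\ref{ss}, $\bar B=\RHom(\cP_\FF,\cP_\FF)_\gp$ is a semisimple algebra in degree zero.

\Step2 \emph{Two liftings of $\bar B$.} Set $B=\End(\cP_O)_\gp$ for the twisting $\zeta$. By Step 1 and the long exact sequence for multiplication by $\varpi$, $B$ is torsion-free and $B/\varpi=\bar B$.

Let $\mathfrak q\subset\TT'$ be a prime in the support of $\bar B$. For the same reason, the localization at $\mathfrak q$ of $\End(\cP_O)$ for the twisting $\zeta'$ is torsion-free, with reduction $\bar B_{\mathfrak q}\ne0$. So $\mathfrak q$ is in the closure of the support in characteristic zero. By Lemma~\ref{type}, it lies in the image of $M'_{\beta'}$. Its residue field has transcendence degree at least $2d$, so $\mathfrak q=\gp'$. Thus $B'=\End(\cP_O)_{\gp'}$, for the twisting $\zeta'$, is torsion-free and $B'/\varpi=\bar B$.

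The only point of $M'_{\beta'}$ of characteristic zero that specializes over $\gp'$ is the generic one. So $B'[1/\varpi]$ is a form of $B_{\zeta'}(\cP)$. By Nakayama's lemma, $\bar B\ne0$. The same argument for $\zeta$ now shows that $\gp=\gp_\beta$, and that $B[1/\varpi]$ is a form of $B_\zeta(\cP)$.

\Step3 Let $x=b/\varpi^m$ be central and integral over $\TT_\gp$, with $m>0$ and $b\in B$. The image of $b$ in $\bar B$ is central and nilpotent, hence zero. By induction $x\in B$. The ring $\cO_\beta$ is integral over $\TT_\gp$, by Section~\ref{ss:char}. So $B$ is a finite free $\cO_\beta$-algebra, and (i) holds. Likewise $B'$ is a finite free $\cO'_{\beta'}$-algebra.

The center of each simple factor of $\bar B$ therefore contains $F_\beta$ and $F'_{\beta'}$. Over its algebraic closure we get dense homomorphisms $\sigma$ and $\sigma'$ such that $\sigma$ and $\varphi\sigma'$ have the same character of $\TT$. They are conjugate, which proves (ii).

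The first claim in (iii) follows from (\ref{deg}). After enlarging $O$, a finite $B_\zeta(\cP)$-module has a $B$-lattice. Its reduction is a vector space over $F'_{\beta'}$, so its rank is divisible by $D_\ell$.
\end{proof}

\subsection{The generic fibre}
Let $\cP_0$ corepresent the microstalk at the point where the Kostant section meets $\Nilp$. By \cite{NT}, for $\zeta=1$ this microstalk is a shift of the Whittaker functional. By \cite{GLC}, there is a $\QCoh(Y)$-linear equivalence $\cC_1\iso\on{IndCoh}_{\Nilp}(Y)$ taking the Whittaker functional to global sections. For $\zeta=1$ the map $\chi\mapsto\beta(\chi)$ is bijective. So for each $\chi$ the algebra $B_1(\cP)$ is a matrix algebra over $\CC(M_\beta)$. Its size $m(\cP)$ is additive in $\cP$, and $m(\cP_0)=1$. The number $m(\cP_\xi)$ is the multiplicity of $\xi$ in the characteristic cycle of the untwisted eigen-sheaf.

\begin{Pp}\label{div}
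The algebra $B_\zeta(\cP_0)$ is a division algebra of dimension $D(n)$. The algebra $B_\zeta(\cP)$ is the matrix algebra of size $m(\cP)$ over it.
\end{Pp}
\begin{proof}
We may assume that $\cP$ contains $\cP_0$. By induction on the number of primes dividing $n$, Proposition~\ref{cong} gives $\dim B_\zeta(\cP)=D(n)m(\cP)^2$. Applied to each $\ell\mid n$, it shows that $D(n)$ divides the dimension of every $B_\zeta(\cP_0)$-module. So $B_\zeta(\cP_0)$ has no proper nonzero left ideals, and is a division algebra.

Compare the dimensions for $\cP$ and $\cP\oplus\cP_0$. We see that the generic fibre of $\Hom(\cP_0,\cP)$ has rank $m(\cP)$ over this division algebra. So the simple factor of $B_\zeta(\cP)$ that contains $B_\zeta(\cP_0)$ has dimension $D(n)m(\cP)^2$. There are no other factors.
\end{proof}

By Lemma~\ref{lat}, the Hecke functors preserving $\chi$ are those of $\Rep(\bar H)$. So $Z(H)$ acts trivially on $\cHom(\cP_0,\cP_0)$. Let $Y_\beta\subset Y$ classify local systems of type $\beta$. It is nonempty by Proposition~\ref{div}, and irreducible by Lemma~\ref{geom}. The function field of its coarse space has degree $|Z(H)|^{2g}$ over $\CC(M_\beta)$, and is central in $B_\zeta(\cP_0)$.

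\begin{Pp}\label{center}
This field is the whole center of $B_\zeta(\cP_0)$.
\end{Pp}
\begin{proof}
\Step1 Let $M^\circ\subset M_{\beta,\CC}$ classify irreducible local systems without automorphisms. By Proposition~\ref{sep}, the center is the function field of a finite \'etale cover of $M^\circ$.

The variety $M^\circ$ is homeomorphic to its de Rham version. The latter has a dense open subset that is an affine bundle over the space of regularly stable $\bar H$-bundles of the given type. Under our assumption on $g$, the complement of this space in $\Bun_{\bar H}$ has codimension at least two (\cite{FV}, Proposition 6.0.2). The fundamental group of a component of $\Bun_{\bar H}$ is the group of components of the gauge group, namely $H^1(X,\pi_1\bar H)=Z(H_{sc})^{2g}$. So $\pi_1(M^\circ)$ is a quotient of this group. As $\mathcal X^{sc}_\beta$ is irreducible, it gives the universal cover of $M^\circ$.

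The center thus corresponds to a subgroup $\Xi\subset(\Ls_w/\Ls_r)^{2g}$ that contains $(\Ls/\Ls_r)^{2g}$. Its order divides $D(n)$.

\Step2 Let $\ell\mid n$, and let $\nu\in\Xi$ have order $\ell^a$. Represent $\nu$ by dominant weights $\nu_j$. The function $f(h_1,\dots,h_{2g})=\prod_j\on{tr}(h_j,V^{\nu_j})$ on $\mathcal X^{sc}_\beta$ has weight $\nu$ under $Z(H_{sc})^{2g}$. So it lies in the center, and $f^{\ell^a}\in\cO_\beta$. By Proposition~\ref{cong}(i), $f\in B$.

The dimension of $B/\varpi$ over $F'_{\beta'}$ is $D(n')$, which is prime to $\ell$. So the center of some simple factor is separable over $F'_{\beta'}$. There the image of $f$ is purely inseparable over $F'_{\beta'}$, hence lies in it. This image and the function $\varphi^*f$ on the integral scheme $\mathcal X'^{sc}_{\beta',\FF}$ have the same $\ell^a$-th power. So $\varphi^*f\in F'_{\beta'}$.

By Lemma~\ref{geom}, $\varphi^*f\ne0$. It has weight $\nu$ under the group scheme $Z(H'_{sc})^{2g}$, so this weight is trivial. That is, $\nu_j\in\Lambda'^\sharp_r\subset\Lambda$. By Lemma~\ref{lat}, $\nu_j\in\Ls$. Thus $\Xi=(\Ls/\Ls_r)^{2g}$.
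\end{proof}

\subsection{End of the proofs}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{main}]
The components of $Y$ are the $Y_\beta$ with $\beta\in\pi_1(H)$. By Lemmas~\ref{lat} and \ref{type}, each of them is $Y_{\beta(\chi)}$ for some $\chi$. The characters giving the same component form a coset of $\Ls/\Ls_r$, which the Hecke functors permute transitively. By Proposition~\ref{sep} and Lemma~\ref{type}, $\cC^\chi_\zeta$ vanishes over the other components of $Y^{irr}$.

Choose one $\chi$ for each $\beta$. On $Y_\beta^{irr}$ set $\cA=\cHom(\cP_0,\cP_0)^{op}$, with $\cP_0\in\cC_\zeta^\chi$. The rank of the center of a bundle of semisimple algebras is locally constant. So by Propositions~\ref{sep}, \ref{div} and \ref{center}, $\cA$ and all the $\cHom(\cP_0\oplus\cP,\cP_0\oplus\cP)$ are Azumaya algebras. It follows that $\cP_0$ generates every $\cP\in\cC^\chi_\zeta$ under $\QCoh(Y^{irr}_\beta)$.

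Any object $F$ is a summand of $\He_{V^*,x}\He_{V,x}F$ for $V\ne0$. So $\cP_0$ also generates the summands for the other characters of the coset. By the Barr--Beck theorem, the t-exact functor $\cHom(\cP_0,-)$ is the required equivalence.

Generically $\cA$ is a division algebra of dimension $D(n)/|Z(H)|^{2g}$. This equals $N^2$, because $e\,|Z(H)|=\prod_{\alpha\ \mathrm{simple}}n_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eigen}]
The fibre of $\cA$ at $\sigma$ is a matrix algebra. With Proposition~\ref{c0} this gives (i). For each $\chi$ in the coset attached to $\sigma$, the algebra $\cHom(\cP_\xi,\cP_\xi)$ has rank $N^2m(\cP_\xi)^2$. So the microstalk of the $\chi$-part of $\cK_\sigma$ at $\xi$ has dimension $Nm(\cP_\xi)$. This is (ii). Part (iii) follows from Proposition~\ref{sep} and (\ref{sector}), since $s\cK_\sigma\iso\cK_\sigma$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{no}]
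An equivalence would split $\cA$ over the generic $Z(H)$-gerbe of $Y_\beta$. So there would be an $\cA$-module of rank $N$, on which $Z(H)$ acts by a character. Tensor it with a minuscule or trivial representation $V$ having the inverse central character. We get a module of dimension $N\dim V$ over the division algebra. Hence $N$ divides $\dim V$, which is at most $2^{\on{rk}G}$.

Let $s$ and $s_0$ be the numbers of positive and of simple short coroots. By (\ref{N}), $N\ge n^{(2g-2)s-s_0}$. If $\on{rk}G\ge2$, then $s\ge\on{rk}G$ and $s>s_0$. If $\on{rk}G=1$, then $g\ge3$. In both cases $N>2^{\on{rk}G}$, a contradiction. The last claim follows by \cite{GLC}.
\end{proof}

\subsection{Examples}
(1) If $n$ is prime to $|Z|$ and to the lacing number, then $H$ is the Langlands dual of $G$, and $N=n^{\dim\Bun_G}$.

(2) Let $G=\on{SL}_2$. For odd $n$ we get $H=\on{PGL}_2$ and $N=n^{3g-3}$. The two characters of $Z$ correspond to the two topological types of $\sigma$. For even $n$ we get $H=\on{SL}_2$ and $N=n^{3g-3}/2^g$, and both characters occur in each $\cK_\sigma$. For $n=2$ the number $N=2^{2g-3}$ is the dimension of a half-spin representation attached to the orthogonal space $H^1(X,\sigma)$, as Waldspurger's formula suggests.

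\end{document}
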